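# The skew Loebl–Komlós–Sós Conjecture for large trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klimošová, Piguet and Rozhoň conjectured that an $n$-vertex graph with at least $rn$ vertices of degree at least $k$ contains every tree with $k$ edges that has a colour class of size at most $r(k+1)$. We prove this for every $r<\frac12$ and all sufficiently large $k$. The statement has no error term, and it puts no restriction on the density of the graph or on the degrees of the tree. It implies the approximate Loebl–Komlós–Sós theorem of Hladký, Komlós, Piguet, Simonovits, Stein and Szemerédi. The proof uses neither the regularity lemma nor the sparse decomposition.

## 1 Introduction

How many vertices of degree $k$ force a given tree with $k$ edges? The classical prediction is the following.

**Conjecture 1.1** (Loebl, Komlós, Sós [EFLS95]). *If at least half of the vertices of a graph have degree at least $k$, then the graph contains every tree with $k$ edges.*

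For large dense graphs this was proved approximately by Piguet and Stein [PS12], and exactly by Cooley [Coo09] and by Hladký and Piguet [HP16]. These papers built on the work of Ajtai, Komlós and Szemerédi [AKS95] and of Zhao [Zha11]. For graphs of arbitrary density, an approximate version was proved in a series of four papers [HKPSSS17]. The related Erdős–Sós Conjecture on the average degree has recently been proved (see [RS26, Woo26]); we do not use that result.

The examples that make Conjecture 1.1 tight involve balanced trees. Following a question of Simonovits, Klimošová, Piguet and Rozhoň proposed that the right proportion is determined by the smaller colour class.

**Conjecture 1.2** ([KPR20]). *Let $0<r\le\frac12$. An $n$-vertex graph with at least $rn$ vertices of degree at least $k$ contains every tree of order at most $k+1$ that has a colour class of size at most $r(k+1)$.*

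They proved it approximately for dense graphs. It is known for paths and for trees of diameter at most five [Roz18]. Pokrovskiy [Pok24] proved it approximately in sparse graphs for trees of bounded degree. Our main result is exact and applies to all shapes of trees.

**Theorem 1.3** (Main result). *For every $\varepsilon>0$ there is $k_0$ such that the following holds for $k\ge k_0$. Let $T$ be a tree with $k$ edges and a colour class of size $a$, where $\varepsilon k\le a\le(\frac12-\varepsilon)k$. Then every $n$-vertex graph with more than $(a-1)n/k$ vertices of degree at least $k$ contains $T$.*

**Corollary 1.4.** *For every $r<\frac12$, Conjecture 1.2 holds for all sufficiently large $k$.*

**Corollary 1.5.** *For $\alpha>0$ and large $k$, an $n$-vertex graph with at least $n/(2+2\alpha)$ vertices of degree at least $(1+\alpha)k$ contains every tree of order $k$.*

Corollary 1.5 contains the main theorem of [HKPSSS17]. The bound in Theorem 1.3 cannot be lowered below $(a-1)n/(k+1)$. To see this, take disjoint copies of $K_{k+1}$, and in each copy keep only the edges meeting $a-1$ fixed vertices. This graph contains no tree with $a$ disjoint edges. We do not treat $r=\frac12$ or small $k$.

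Several ideas come from earlier work. Cutting a tree into small pieces goes back to [AKS95]. Random splitting of the host graph and separate treatment of huge degrees are taken from [HKPSSS17]. Postponing leaves, and giving priority to neighbours of small degree, appear in [PS12, KPR20]. Passing from an approximate to an exact result through near-extremal blocks follows [Zha11, Coo09, HP16].

In Section 2 we clean the host graph and turn the hypothesis into an inequality between local charges. In Section 3 we divide trees into three types. Section 4 contains an overview and the basic embedding tools, and Section 5 treats the three types. Section 6 concludes the proof.

## 2 Notation and preliminaries

### 2.1 General notation

We write $N_X(u)=N(u)\cap X$, $d_X(u)=|N_X(u)|$ and $y^+=\max(y,0)$. Constants in a hierarchy $c_1\gg c_2\gg\dots$ are chosen from left to right. The constant in $O(c_i)$ depends only on earlier constants. The root of a rooted tree is on level $0$.

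The *double graph* on $(X,Y)$ is the bipartite graph between disjoint copies of $X$ and $Y$, with the adjacency of the host graph. Suppose a subgraph of it has minimum degree at least $|F|$. Then the tree $F$ can be embedded greedily, with its colour classes in $X$ and $Y$, and with one vertex prescribed. *Peeling at threshold $t$* means deleting vertices of degree less than $t$, one at a time. If $g$ vertices are peeled, then at most $tg$ edges disappear.

A *slice* of density $p$ contains each vertex independently with probability $p$. A count inside a slice is *normalised* by dividing it by $p$. We use Chernoff's bound without comment: with probability $1-o(1)$, each of $k^{O(1)}$ given sets $Y$ has normalised size $|Y|\pm o(|Y|+k)$.

### 2.2 The setting

Suppose Theorem 1.3 fails for some $\varepsilon$. Then there is a sequence of counterexamples $(G_0,T)$ with $k\to\infty$. The words *bounded* and *linear*, and the symbol $o(\cdot)$, refer to this sequence. We pass to subsequences freely.

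Let $A$ and $B$ be the colour classes of $T$, with $|A|=a$. Put
$$b=|B|=k+1-a,\qquad \rho=\frac b{a-1}.$$
Thus $b-a\ge2\varepsilon k$ and $\rho+1=k/(a-1)$. Fix constants $\varepsilon\gg\sigma\gg1/C$ and put $\delta=\varepsilon/(5C)$.

For $F\subseteq T$ let $\alpha(F)=|F\cap A|$, and call this the *mass* of $F$. Let $T(y)$ be the subtree formed by $y$ and its descendants. We root $T$ at a vertex of $A$ such that $\alpha(T(y))\le a/2$ for all $y$ on level at least $2$. A vertex of $A$ at or next to a centroid for the mass will do.

*Pruning* means deleting the leaves of $T$ that lie in $B$. Let $T'$ be the pruned tree. Every $B$-vertex of $T'$ has a child, so a pruned subtree $T(y)$ has at most $2\alpha(T(y))$ vertices. A leaf whose parent is embedded on a vertex of degree at least $k$ in $G_0$ can be *postponed* and added at the very end.

### 2.3 Cleaning the host graph

**Lemma 2.1.** *Let $\Omega\ge10$ be a constant. There are a connected subgraph $G$ of $G_0$ and a partition $V(G)=L\cup S$ such that all vertices of $L$ have degree at least $k$ in $G_0$ and the following holds. Write $x(u)=d_L(u)$, $\mathrm{df}(v)=(k-\deg v)^+$ and $L_0=\{v\in L:x(v)=0\}$.*

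*(a) $S$ is independent and $e(G)\le k|L|$. Each $v\in L$ has degree between $k-2k/C$ and $\Omega k$, and has degree at most $k$ if it has a neighbour in $S$.*

*(b) $x(u)\ge\delta k$ for all $u\notin L_0$. In particular, $G$ has minimum degree at least $\delta k$.*

*(c) The following quantity is positive:*
$$\Phi=k|L|+\frac2\Omega\sum_{u\in S}\Big(x(u)-\frac{\Omega k}2\Big)^+-(a-1)\Big(|S|+|L|-\frac{|L_0|}2\Big)-C\sum_{v\in L}\mathrm{df}(v).$$

*Proof.* After deleting edges, we may assume that every edge of $G_0$ has an end of degree exactly $k$. Consider pairs $(G,L)$ in which $G\subseteq G_0$, the vertices of $L$ have degree between $k$ and $\Omega k$ in $G_0$, and every edge meets $L$. For $G=G_0$ and the largest possible $L$, each vertex of degree above $\Omega k$ contributes at least $k$ to the second term of $\Phi$. So $\Phi>0$.

Choose a pair with $\Phi>0$ that minimises $|V(G)|+|L|+e(G)$. It is connected, since $\Phi$ is additive over components. None of the following operations decreases $\Phi$, so none of them is possible:

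- deleting an edge between $S$ and a vertex of $L$ of degree above $k$;
- moving a vertex $v$ with $\mathrm{df}(v)>2k/C$ from $L$ to $S$, deleting its edges to $S$, and deleting $v$ if it becomes isolated;
- deleting a vertex $u\in S$ with $x(u)<\delta k$;
- deleting all edges between $L$ and a vertex $u\in L$ with $0<x(u)<\delta k$.

For example, the last operation gains at least $(a-1)/2$ and loses at most $2C\delta k$. Finally, every edge now has an end in $L$ of degree at most $k$, so $e(G)\le k|L|$. ∎

From now on we work in $G$. The value of $\Omega$ will depend on the type of $T$. Postponing leaves with parents in $L$ is always allowed.

### 2.4 Charges

For $v\in L$ put $j(v)=(k-x(v))^+$. Thus $v$ has $j(v)-\mathrm{df}(v)$ neighbours in $S$. For $v\in X\subseteq L$ put
$$\theta_X(v)=\sum_{u\in N_S(v)}\frac1{d_X(u)}+\frac{C\,\mathrm{df}(v)}{a-1},\qquad \theta(v)=\theta_L(v)\le\theta_X(v).$$

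A vertex $v\in L$ is *weak* if $x(v)<\sigma k$. It is *starved* if $j(v)<\sigma^2k$ and fewer than $k/2$ of its neighbours $u$ have $x(u)\ge\sigma k$. Put $\rho_v=\rho+\frac23$ if $v$ is weak, and $\rho_v=\rho$ otherwise. Let $\mathrm{bon}(v)$ be $\frac2{\Omega(a-1)}$ times the number of $u\in N_S(v)$ with $x(u)>\Omega k/2$. Then $\mathrm{bon}(v)=O(1/\Omega)$.

**Lemma 2.2.** *Let $I\subseteq L$ consist of non-starved vertices with $x>a$, and let $X=L\setminus I$. Declare some edges between $I$ and $X$ to be* paying, *each with $x<k$ at its end in $X$. Let $z(v)$ be the number of paying edges at $v$. Define*
$$\mathrm{ch}(v)=\begin{cases}\rho\,(z(v)/a-1)&\text{if }v\in I,\\ 1&\text{if $v$ is starved},\\ \theta_X(v)-\rho_v(1+z(v)/a)&\text{otherwise.}\end{cases}$$
*Then $\sum_{v\in L}\mathrm{ch}(v)<\sum_{v\in L}\mathrm{bon}(v)$.*

*Proof.* Give the amount $-\rho$ to each $v\in I$. Give $\theta_X(v)-\rho$ to each $v\in X$, less $\frac12$ if $v$ is weak. By Lemma 2.1(c), the total is less than $\sum\mathrm{bon}(v)$.

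Move $\rho/a$ along each paying edge towards $I$. Let each weak vertex send $4(\rho+1)^2/k$ to each starved neighbour, which costs it less than $\frac16$. A starved vertex has at least $k/3$ weak neighbours and pays at most $\rho(\rho+1)$. So every $v$ ends with at least $\mathrm{ch}(v)$. ∎

For a set $E$ disjoint from $X$, define its *capacity*
$$\mathrm{cap}_X(E)=\min_{t\ge0}\big(t+|\{u\in E:d_X(u)>t\}|\big).$$

**Lemma 2.3.** *Let $v\in X$, $j=j(v)\ge\sigma^2k$, and $\max(\theta_X(v),1+\varepsilon)\le\theta\le1/\sigma$.*

*(i) For $t\ge a/C$, at least $j-\theta t$ vertices $u\in N_S(v)$ have $d_X(u)>t$. Moreover, $\mathrm{cap}_X(N_S(v))\ge j/\theta$.*

*(ii) Let $\theta=\rho_v(1+y)+\kappa$, where $y=z/a$ and $z,\kappa\ge0$. Then*
$$j/\theta+z\ge\Big(1+\frac{y^2}{1+y}-\kappa\Big)\min(a,j/\rho_v).$$
*If $x(v)\le(1-s)a$ for a constant $s>0$ and $z\le a$, then also $j/\rho_v\ge(1+\varepsilon s/8)a$ and $j/\theta+z\ge(1+\varepsilon s/16-2\kappa)a$.*

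*Proof.* Each neighbour with $d_X(u)\le t$, and each unit of $\mathrm{df}(v)$, contributes at least $1/t$ to $\theta_X(v)$. This gives the first claim. Now $t+(j-\theta t)^+\ge j/\theta$. For $t<a/C$, use $j-\theta a/C\ge j/\theta$.

Part (ii) follows from $\frac1{1+y}+y=1+\frac{y^2}{1+y}$. For the bound on $j/\rho_v$, use $j\ge b-1+sa$, and $j\ge(1-\sigma)k$ if $v$ is weak. ∎

### 2.5 Closed vertices

**Definition 2.4.** Given a small $\eta>0$, a vertex $v\in L$ is *closed* if it has a neighbour in $S$ whose neighbourhood $P_v$ satisfies the following:

- $\big||P_v|-a\big|\le\eta k$ and $|N_L(v)\triangle P_v|\le\eta k$;
- the set $Q_v=\{u\in N_S(v):|N(u)\triangle P_v|\le\eta k\}$ has at least $b-\eta k$ elements.

A *co-centre* of $v$ is a vertex of $P_v$ adjacent to all but $\sqrt\eta k$ vertices of $Q_v$.

A closed vertex $v$ has at most $4\eta k$ neighbours outside $P_v\cup Q_v$. All but $\sqrt\eta k$ vertices of $P_v$ are co-centres, including $v$ itself. Counting paths of length two through $Q_v$ shows that each vertex is a co-centre of at most $4k$ closed vertices.

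## 3 Trees

A *leg* at a vertex $y$ is a subtree $T(y')$ of mass $o(k)$, where $y'$ is a child of $y$. The bound $o(k)$ is uniform in each family of legs that we consider.

**Definition 3.1.** The tree $T$ is of

- *Type B* if for every $\beta>0$ there are legs of total mass at least $a-\beta k$ that hang at boundedly many vertices of $B$;
- *Type C* if it is not of Type B and has a descending path $y_0\dots y_{12}$ such that $T(y_{12})$ has linear mass and $|T(y_1)\setminus T(y_{12})|\le\delta k/10$;
- *Type A* otherwise.

By a diagonal argument, we may assume that the type does not change on passing to a subsequence. If $T$ is not of Type B, we may also assume that there is $\beta_0>0$ such that legs at boundedly many vertices of $B$ always have total mass at most $a-\beta_0k$.

**Lemma 3.2.** *Let $T$ be of Type A. For every $\beta>0$ there are legs with $o(k)$ vertices each, of total mass at least $a-\beta k$, that hang at boundedly many vertices. There is also a vertex $h\in A$ whose legs of this kind have linear mass.*

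*Proof.* Consider the path from the root to a vertex $y$ with $T(y)$ of linear mass. Split it into segments of length $12$. Since $T$ is not of Type C, each segment accounts for more than $\delta k/10$ vertices. So the path has length $O(1/\delta)$.

For $\tau>0$, let $W_\tau$ be the set of $y$ with $\alpha(T(y))\ge\tau k$. This set is bounded. Let $f(\tau)$ be the limit of the average number of ancestors that a vertex of $A$ has in $W_\tau$. As $\tau\to0$, the value $f(\tau)$ increases to a finite limit $f(0)$. Let $\tau_k\to0$ so slowly that the average for $W_{\tau_k}$ is at most $f(0)+o(1)$.

Choose $\tau$ with $f(0)-f(\tau)<\beta/2$. Then all but $\beta k/2+o(k)$ of the mass lies in components of $T-W_\tau$ of mass less than $\tau_kk$. Those with more than $\sqrt{\tau_k}\,k$ vertices have total mass $o(k)$, and we discard them. The vertex $h$ exists because $T$ is not of Type B. ∎

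**Definition 3.3.** A set of *slots* is a set of linearly many $A$-vertices of bounded degree in $T'$ with one of two properties. Either their neighbourhoods in $T'$ are pairwise disjoint, or they are all leaves of $T'$ and each of their parents has $o(k)$ children. Let $D=o(k)$ be the largest number of slots with a common neighbour in $T'$.

**Lemma 3.4.** *If $T$ is not of Type B, then it has slots. If a family of legs contains linearly many $A$-vertices other than the roots of the legs, then there are slots among these vertices.*

*Proof.* Suppose $T$ is not of Type B. For fixed $K$, the $B$-vertices with at least $k/K$ children are boundedly many. All but $o(k)$ of their children are roots of legs. Hence linearly many $A$-vertices have a parent with $o(k)$ children. In the second statement this is assumed.

Suppose these $A$-vertices have linearly many distinct parents. Take one child of each parent, and keep those of bounded degree. Each of them shares a neighbour only with its grandparent and its grandchildren in the selection, so linearly many have pairwise disjoint neighbourhoods.

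Otherwise there are only $o(k)$ such parents. Then all but $o(k)$ of the $A$-vertices in question are leaves of $T'$. ∎

## 4 Embedding small trees

### 4.1 Overview of the embedding procedures

The extremal example suggests placing $A$ in $L$. Consider a vertex of $A$ embedded on $v$. It can pass its small branches through its neighbours in $S$, those of smallest degree first. This serves mass $j(v)/\theta(v)$. The remaining branches go through its neighbours in $L$. When $\theta(v)\le\rho$, the two methods together just suffice, and by Lemma 2.2 this inequality holds on average.

A vertex of $B$ with many branches needs an image $u$ with $x(u)$ about $a$. The paying edges compensate for vertices that have no such neighbour.

There is room to spare unless $v$ is closed, and closed vertices are handled by exact arguments. For Types B and A, almost all of $T$ consists of legs at boundedly many vertices, so the argument is local. For Type C, we show that almost all vertices are closed, and then we split $T$ between two nearly extremal blocks.

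### 4.2 Completing an embedding

**Lemma 4.1.** *Fix $\gamma>0$. Let $|U_1|\le3k$, $|U_2|\le k-2k/C-\gamma k$ and $t=o(k)$. Then all but $o(k)$ vertices $w\in L\setminus U_1$ are* alive *in the following sense. Every rooted tree with at most $t$ vertices embeds with its root on $w$, its even levels in $L\setminus U_1$, and its odd levels outside $U_2$.*

*Proof.* Peel the double graph on $\big(L\setminus U_1,\ V(G)\setminus(U_2\cup L_0)\big)$ at threshold $t$. Suppose that $g_1$ and $g_2$ vertices are peeled from the two sides. By Lemma 2.1,
$$\gamma kg_1\le t(g_1+g_2),\qquad \delta kg_2\le3\Omega k^2+t(g_1+g_2).$$
Hence $g_2=O(k)$ and $g_1=O(t)$. ∎

**Lemma 4.2.** *Suppose a subtree of $T$ is embedded. Suppose that what remains, apart from postponed leaves, is a bounded number of groups of legs, pruned or not, with $o(k)$ vertices each. The legs of a group hang at a single embedded vertex. Assume that the embedded part and these legs have at most $k-\sigma^4k$ vertices in total.*

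*Let $\gamma$ be small in terms of the number of groups. Assume that the groups have disjoint* reserved *sets of unused neighbours of their attachment points, each of one of two kinds.*

*(i) The set lies in $L$, and its size exceeds the number of even-level vertices in the group by $\gamma k$.*

*(ii) Its size exceeds the number of legs in the group by $\gamma k$. For every set $U$ of at most $2k$ vertices, all but $\gamma k/2$ of its members have at least $\gamma k/2$ neighbours in $L\setminus U$.*

*Then the embedding extends to all the legs. The even levels of legs of kind (i) and the odd levels of legs of kind (ii) are embedded in $L$.*

*Proof.* We embed one leg at a time. Let $U_2$ be the set of used or reserved vertices.

For kind (i), let $U_1$ be $U_2$ minus the reserved set of the current group. Lemma 4.1 gives an alive vertex in that set, and we root the leg there. Then we shrink the reserved set, removing its used vertices first, so that (i) holds again.

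For kind (ii), let $U_1=U_2$. Put the root on a reserved vertex with $\gamma k/2$ neighbours in $L\setminus U_1$. Embed the subtrees of its children one by one from alive vertices among these neighbours.

Throughout, $|U_2|\le k-\sigma^4k/2$. ∎

### 4.3 Scheduling

**Lemma 4.3.** *Let $\omega>0$ be small. Let a set $E$ of at most $k$ vertices be split into at most $\omega^{-5}$ classes. Suppose each class $K$ has a* deadline *$m_K$, with $\min(d_X(u),k)\le m_K+\omega k$ for all $u\in K$.*

*Consider a process whose steps have duration at most $\omega^{11}k$. Each step uses vertices of one class, and the total use in any period exceeds its duration by at most $o(k)$. Call $K$* available *if it has $\omega^{10}k$ unused vertices and the elapsed time is at most $m_K-\omega^{10}k$.*

*If we always choose an available class with the earliest deadline, then the process can run until time $\min(\mathrm{cap}_X(E),k/2)-3\omega k$.*

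*Proof.* Suppose no class is available at time $t<k/2-3\omega k$. If all classes are exhausted, then $t\ge|E|-\omega k$.

Otherwise, let $K$ be the last class in the order of deadlines that is not exhausted. It was available until some time $t^*\ge m_K-\omega^{10}k$. The later classes were used only after $t^*$, and they are exhausted. They contain every $u$ with $d_X(u)>m_K+\omega k$. So $t-t^*\ge\mathrm{cap}_X(E)-m_K-2\omega k$. ∎

The next lemma provides extra room at a vertex that is not closed.

**Lemma 4.4.** *Let $\varepsilon\gg\eta\gg\varepsilon_1$ and $c=\eta^{20}$. Let $w\in L$ be non-closed, with $|x(w)-a|\le\varepsilon_1a$ and $\theta(w)\le\rho+\varepsilon_1$. Take a slice of constant density, and mark each of its vertices with probability $\eta$. With probability $1-o(1)$ the following holds, where all counts are taken in the slice and normalised.*

*(i) The unmarked vertices of $N_S(w)$ have capacity at least $(1-4\varepsilon_1)a$ with respect to $L$.*

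*(ii) For every $U\subseteq L$ with $|U|\le a+ck$, either $ck$ marked vertices of $N_S(w)$ each have $ck$ neighbours outside $U$, or $w$ has $ck$ neighbours in $L\setminus U$.*

*Proof.* Part (i) follows as in Lemma 2.3(i), since $(1-\eta)\rho>1+\varepsilon$.

Suppose (ii) fails for $U$. Then all but $2ck/\eta$ vertices of $N_S(w)$ have degree at most $a+3ck$. Since $\theta(w)\le\rho+\varepsilon_1$, it follows that $\mathrm{df}(w)\le\eta^{10}k$, and that all but $\eta^{10}k$ vertices of $N_S(w)$ have degree within $\eta^8k$ of $a$.

Choose a marked vertex $u_0$ of such degree that has fewer than $ck$ neighbours outside $U$. Then $|U\setminus N(u_0)|\le2\eta^8k$. As $N(u_0)$ does not witness that $w$ is closed, one of two things happens in $G$:

- $\eta^3k$ vertices of $N_S(w)$ each have $\eta^3k$ neighbours outside $N(u_0)$;
- $w$ has $\eta^3k$ neighbours in $L\setminus N(u_0)$.

Either alternative is inherited by the slice and its marked part, and contradicts the choice of $U$. We have used concentration for only $O(k^2)$ sets. ∎

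### 4.4 Filling a nearly complete pair

**Lemma 4.5.** *Suppose $T$ has slots. For every $\delta_1>0$ there are $K$ and $\eta>0$ with the following property. Let $P\subseteq L$ and $Q$ be disjoint sets with $a+\varepsilon k\le|Q|\le20k$. Suppose each vertex of $Q$ is adjacent to all but $\eta k$ vertices of $P$, and each vertex of $P$ has at least $\delta_1k$ neighbours in $Q$. Let $m|Q|$ be the number of non-adjacent pairs in $P\times Q$, and put $e=\lfloor KDm/k\rfloor$.*

*Let $F$ be a subtree of $T'$ that contains at least half of the slots and has $\alpha(F)\le|P|-e$. Then $F$ embeds with $A$ in $P$ and $B$ in $Q$.*

*We may prescribe the image of one vertex that is not a slot. It can be a $B$-vertex placed anywhere in $Q$, or an $A$-vertex placed on a vertex adjacent to all of $Q$.*

Since $D=o(k)$, we have $e=o(m)$. Taking $\eta<1/K$, we also have $e<D$.

*Proof.* Choose $s$ slots of $F$ that are not adjacent to a prescribed $B$-vertex, where $s/k$ is a small constant. Take $Q_1\subseteq Q$ of size $\varepsilon k/2$ in which each vertex of $P$ has at least $\varepsilon\delta_1k/50$ neighbours. Call $w\in P$ *typical* if it misses at most $\sqrt\eta k$ vertices of $Q$. At most $20\sqrt\eta k$ vertices of $P$ are atypical.

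Embed the forest obtained from $F$ by deleting the chosen slots, starting each component from one vertex and beginning with the prescribed vertex. Put $A$-vertices on typical vertices. Put each neighbour of a chosen slot on a uniformly random admissible vertex of $Q_1$. Put the other $B$-vertices in $Q\setminus Q_1$. There is always room, because at least $s$ vertices of $P$ stay unused.

Fix $w\in P$, and suppose it misses $m_w$ vertices of $Q$. Given the past, each random choice is adjacent to $w$ with probability at least $\pi=\max(\pi_0,1-K_1m_w/k)$. Here $\pi_0>0$ and $K_1$ are constants independent of $\eta$. So these events dominate independent events of probability $\pi$.

Call $w$ *compatible* with a slot if it is adjacent to the images of all neighbours of the slot. Let $\Delta_0$ bound the degrees of the slots. In the independent model, the number of compatible slots has mean at least $\pi_0^{\Delta_0}s$ and variance $O(Ds(1-\pi))$. By Chebyshev's inequality, $w$ has fewer than $\pi_0^{\Delta_0}s/2$ compatible slots with probability $O(Dm_w/k^2)$. So in some outcome at most $e$ vertices fail in this way.

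Take $s$ unused vertices of $P$ that do not fail. Each slot is compatible with all but $\Delta_0\eta k$ of them, and each of them is compatible with more than $\Delta_0\eta k$ slots. Hall's theorem completes the embedding. ∎

## 5 Main embedding lemmas

### 5.1 Trees of Type B

**Lemma 5.1.** *$T$ is not of Type B.*

*Proof.* Suppose it is. Some $h\in B$ has legs of linear mass. Either linearly many of these legs are single vertices of $T'$, or they contain linearly many $A$-vertices other than their roots. Let $\sigma_1k$ be the corresponding number. Take $\Omega=10$ and
$$\sigma_1,\delta\gg\eta_1\gg\eta_2\gg\varepsilon_1\gg\gamma\gg\nu\gg\beta .$$
Let $T_0$ be $T'$ minus the legs given by Definition 3.1, among which we include those at $h$. Then $|T_0|\le3\beta k$. All legs in this proof are pruned.

Call a vertex $u$ *medium* if $x(u)\ge(1-\varepsilon_1)a$, *big* if $x(u)\ge a$, and *very big* if $x(u)\ge a+\gamma k$. Let $D_0$ be the sum of $x(u)$ over the vertices that are not medium. Lemma 2.1(c) gives
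$$\sum_{u\notin L_0}(x(u)-a+1)+\sum_{u\text{ very big}}x(u)/5>0.\tag{5.1}$$
The vertices that are not medium contribute at most $-\varepsilon_1D_0/2$ to this sum.

**Very big vertices.** Peel the double graph on $L$ and the medium vertices at threshold $\nu k$. Suppose $g_1$ and $g_2$ vertices are peeled from the two sides. Then $g_1k/2\le D_0+\nu k(g_1+g_2)$, and the peeled medium vertices have total $x$-value at most $\nu k(g_1+g_2)$. So this total is at most $5\nu D_0$.

Suppose a very big vertex survives. Embed $T_0$ in the surviving graph, with $h$ on that vertex. Reserve sets of kind (i) greedily, dealing with $h$ last. Before $h$, we have needed less than $(1-\varepsilon_1)a$ vertices, and at the end less than $a+\gamma k$. Lemma 4.2 embeds $T$. So all very big vertices are peeled.

**A good big vertex.** Now start from the double graph on $L$ and the medium vertices that are not very big. Repeatedly delete vertices of $L$ that miss $\varepsilon_1k$ of their neighbours in $G$, and vertices of the other side that have degree below $\nu k$.

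If $g_1$ and $g_2$ vertices are deleted, then $\varepsilon_1kg_1\le2D_0+\nu kg_2$ and $g_2a/2\le10kg_1$. So $g_1\le4D_0/(\varepsilon_1k)$. The remaining big vertices with $\varepsilon_1k$ deleted neighbours therefore contribute $O(\gamma)D_0$ to (5.1), and so do the deleted ones.

Hence some big vertex $u$ survives and has fewer than $\varepsilon_1k$ deleted neighbours. Put $N=N_L(u)$, so that $a\le|N|<a+\gamma k$. Each surviving vertex of $L$ has $\varepsilon k$ surviving neighbours outside $N$. So we can embed $T_0$ with $h$ on $u$ and with no $B$-vertex in $N$.

**Case 1: $h$ has $\sigma_1k$ single-vertex legs.** Reserve sets of kind (i) for all other legs. Follow the proof of Lemma 4.2, adding $N$ to $U_2$. This is allowed as long as at most $\varepsilon k/2$ vertices outside $N$ are reserved or are images of $A$-vertices.

If this remains true to the end, then $N$ contains no $B$-vertex, so it has room for the single-vertex legs. If it stops being true, then $N$ has enough unused and unreserved vertices for those legs at that moment. We reserve them and continue as in Lemma 4.2.

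**Case 2: the legs at $h$ contain $\sigma_1k$ vertices of $A$ other than their roots.** Call $y\notin N$ an *outlet* if it has $\eta_1k$ neighbours in $L\setminus N$. Call $w\in N$ *open* if it is adjacent to $\eta_1k$ outlets.

By Lemma 4.1, a leg can be rooted at an unused open vertex with all its other vertices outside $N$. This works as long as fewer than $\eta_1k/2$ vertices are used.

Suppose there are $\eta_2k$ open vertices. Embed in this way legs of total mass $\eta_2k/2+o(k)$, each of mass at least $2$. This saves $\eta_2k/4$ vertices of $N$, and we finish as for a very big vertex. So there are $z<\eta_2k$ open vertices.

We start the embedding afresh. Let $P$ be the set of non-open vertices of $N$. Let $Q$ be the set of medium vertices outside $N$ that are not outlets. Then $u\in Q$, and each vertex of $Q$ misses at most $2\eta_1k$ vertices of $P$.

A vertex outside $N\cup L_0$ that is neither medium nor an outlet has at least $\delta k/2$ surviving neighbours in $N$. So there are only $O(\varepsilon_1)k$ such vertices. It follows that every vertex of $P$ has at least $a+\frac32\varepsilon k$ neighbours in $Q$. Also $|Q|\le20k$.

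Take slots in the legs at $h$, by Lemma 3.4, and let $e<D$ be as in Lemma 4.5. There are three possibilities.

- If $z\ge1$, put $h$ on $u$. Root legs at open vertices as above, starting with one that contains $D$ slots. After at most $z$ legs, mass at least $z+e$ has been embedded outside $P$. Only $O(\eta_2)k$ vertices have been used, so Lemma 4.5 embeds the rest.
- If $z=0$ and $D=1$, then $e=0$, and Lemma 4.5 embeds $T'$.
- If $z=0$ and $D>1$, the slots are leaves of $T'$. Remove $D$ slots with a common parent. Embed the rest by Lemma 4.5 with that parent on $u$. Then put the $D$ slots on unused vertices of $N$.

In all cases $T$ embeds, a contradiction. ∎

### 5.2 Trees of Type A

Suppose $T$ is of Type A. Let $h$ be as in Lemma 3.2, with legs of mass at least $\sigma_1k$. Take slots in these legs. Call a leg $F$ *lean* if $|F|\le2\alpha(F)/\sigma_1$. The lean legs at $h$ have mass at least $\sigma_1k/3$. Fix
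$$\sigma_1,\delta\gg\delta_1\gg\eta_1\gg\eta_2\gg\eta\gg\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3\gg\varepsilon_4\gg\gamma\gg1/\Omega\gg\nu\gg\beta .$$

Call $u$ *rich* if $x(u)\ge(1-\varepsilon_3)a$. Let $I$ be the set of non-starved $v\in L$ that have $x(v)\ge(1+\varepsilon_1)a$ and fewer than $\gamma k$ rich neighbours. Let $X=L\setminus I$. The paying edges are those from $I$ to non-rich vertices of $L$. Each $v\in I$ has $\mathrm{ch}(v)\ge\varepsilon_1/2$ and $d_X(v)\ge(1+\varepsilon_1/2)a$.

A closed vertex $v$ is *subsidised* if at least $\eta_1k$ of its co-centres each have $\eta_1k$ neighbours outside $P_v\cup Q_v$. We call these co-centres its *sponsors*.

**Lemma 5.2.** *Let $v\in X$ be closed.*

*(i) We have $\mathrm{ch}(v)\ge-O(\eta)$. If $v$ is subsidised, then each sponsor $w$ has $\mathrm{ch}(w)\ge\eta_1/2$.*

*(ii) If $v$ is not subsidised, then $x(v)\le a+o(k)$ and $\mathrm{ch}(v)\ge\mathrm{bon}(v)$. If in addition $z(v)>0$, then $\mathrm{ch}(v)\ge\varepsilon_3/2$.*

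*Proof.* Write $Q=Q_v$. An *exit* is a vertex of $L\setminus P_v$, or a vertex of $S$ with $\eta_2k$ neighbours outside $P_v$.

**No co-centre is adjacent to $\eta_2k$ exits.** Otherwise, put $h$ on such a co-centre. By Lemma 4.1, we can embed unpruned lean legs of total mass $\eta_2\sigma_1k/10+o(k)$ through the exits, avoiding $P_v$. The rest of $T'$ then embeds greedily between the co-centres and $Q$.

**Proof of (i).** Let $s=|I\cap P_v|$. Vertices of $Q$ have at most $a+2\eta k-s$ neighbours in $X$. So $Q$ contributes at least $\rho(1+s/a)-O(\eta)$ to $\theta_X(v)$, while $z(v)\le s+\eta k$.

Now let $w$ be a sponsor. The set $Q$ contributes at least $\rho(1+s/a)-O(\sqrt\eta)$ to $\theta_X(w)$, and $z(w)\le s+\eta_2k$. Moreover, $w$ has at least $\eta_1k/2$ further neighbours in $S$, each of degree at most $a+2\eta_2k$. If $w$ is weak, it has at least $a-2\sigma k$ such neighbours. Thus $x(w)<a$, so $w\in X$, and $\mathrm{ch}(w)\ge\eta_1/2$.

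**Set-up for (ii).** Let $R$ consist of $Q$ and the co-centres with fewer than $\eta_1k$ neighbours outside $P_v\cup Q$. Only $O(\eta_1)k^2$ edges leave $R$. Let $P$ be the set of vertices of $L$ with at least $\delta_1k$ neighbours in $Q$. Then $|P\triangle P_v|=O(\sqrt\eta)k$.

Let $Z$ consist of $P\cup P_v\cup Q$ and the vertices with $\delta k/2$ neighbours in $R$. Then $|Z\setminus R|=O(\eta_1)k$. So $G-Z$ has minimum degree at least $\delta k/3$, and each vertex of $L\setminus P$ has $\varepsilon k$ neighbours outside $Z$. Consequently, unpruned trees with at most $\delta k/4$ vertices in total can be grown from vertices of $L\setminus P$ into $G-Z$.

Let $m$ be as in Lemma 4.5 for $(P,Q)$. Let $e=o(m)$ be as there, with $K$ doubled so that a few vertices may be deleted from $P$ and $Q$. Put $t=a-|P|+e$. Then $t=O(\sqrt\eta)k$, and $t\ge1$ by Lemma 4.5.

Suppose we put $h$ on $v$ and embed $O(\sqrt\eta)k$ vertices of whole legs, so that no $B$-vertex lies in $P$ and at least $t$ vertices of $A$ lie outside $P$. Then Lemma 4.5 embeds the rest of $T$. So this is impossible.

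Let $v$ have $z_L$ neighbours in $L\setminus P$. Let it have $z_S$ neighbours in $S$ that each have $\eta_2k$ neighbours outside $P$. Each of these $z_L+z_S$ vertices can take the root of a lean leg that lies entirely outside $P$. Hence
$$t'=t-z_L-z_S\ge1.$$
In particular, $x(v)\le|P|+z_L\le a+e$.

Let $J\supseteq Q$ be the set of the other neighbours of $v$ in $S$. Let $\kappa=\varepsilon/10$.

**Fewer than $\kappa t'k$ edges join $J$ to $L\setminus(P\cup N(v))$.** Suppose otherwise. These edges have degree less than $\eta_2k$ in $J$, and less than $2\delta_1k$ on the other side. So after deleting $t'$ vertices of $J$ and $2t'$ vertices of the other side, we still find a star with its centre in $J$ and $\ell=\lceil\kappa t'/2\rceil$ leaves.

Put the root of a lean leg $F$ on the centre. Put its $\ell$ children of largest mass, or all its children if there are fewer, on the leaves. Their descendants will go into $G-Z$. The other children go to co-centres, and their pruned subtrees stay between the co-centres and $Q$. This places mass at least $\min(\ell,\alpha(F))$ outside $P$.

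Repeat with disjoint stars until mass $t'$ is outside $P$. At most $2/\kappa$ of the legs used are not entirely outside $P$. Then add at most $z_L+z_S$ legs as above, to reach mass $t$. We choose all the stars and roots before the deeper vertices. This is the impossible situation, and the claim follows.

**The count.** Since $v\in P$, we have
$$|J|\ge k-\mathrm{df}(v)-(|P|-1)-z_L-z_S=b+t'-e-\mathrm{df}(v).$$
The average degree in $J$ is at most
$$|P|-m/2+3\kappa t'+6\delta_1z_L\ \le\ d:=a-(1-3\kappa)t'-(z_L+z_S)/2-m/3.$$
By convexity, $\theta(v)\ge(b+t'-e)/d$; the term $\mathrm{df}(v)$ is absorbed by the second term of $\theta$. As $t'\ge1$, $3\kappa b\le a-1$ and $e\le m/3$, this gives
$$\theta(v)\ge\rho+z_S/(2a)\ge\rho+\mathrm{bon}(v).$$
This proves (ii) when $z(v)=0$.

If $z(v)>0$, then $v$ is not rich, so $|J|\ge b+\varepsilon_3a-1-z_S-\mathrm{df}(v)$. Vertices of $I$ do not count towards $d_X$. So the average of $d_X$ over $J$ is at most $a-z(v)-z_S+e$. If this bound is below $a/4$, then $\theta_X(v)\ge3\rho$ and we are done. Otherwise,
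$$\theta_X(v)\ge\frac{b+\varepsilon_3a-1-z_S}{a-z(v)+e-z_S}\ge\frac{b+\varepsilon_3a-1}{a-z(v)+e}\ge\rho\Big(1+\frac{z(v)}a\Big)+\frac{\varepsilon_3}2.\qquad∎$$

Let each sponsor send $\eta_1/(16k)$ to each vertex that it sponsors. All sponsors and subsidised vertices then have charge at least $\varepsilon_4$. Let $Z$ now denote the set of vertices of charge at least $\varepsilon_4$. It contains $I$ and the starved vertices.

Call the closed vertices outside $Z$ *tame*. By Lemma 5.2, they have $z=0$, $j\ge b-o(k)$ and $\theta\le\rho+\varepsilon_4$. We split the remaining vertices of $L\setminus Z$ into three sets:

- $N_1$: those with $x\ge(1+\varepsilon_1)a$;
- $N_2$: those with $x\le(1-\varepsilon_1)a$ or $z\ge\varepsilon_2k$;
- $N_3$: the rest.

Let $Y_1=Y_2$ be the set of rich vertices, and let $Y_3=\{u:x(u)\ge(1-\sqrt{\varepsilon_1})a\}$.

Each vertex of $N_i$, and each tame vertex, has $\gamma k$ neighbours in $Y_i$. For $N_1$ this holds because the vertex is not in $I$. For a vertex with $z\ge\gamma k$, use its neighbours in $I$. In all other cases use Lemma 2.3.

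Let $\Gamma_i$ be the double graph between $Y_i$ and the union of $N_i$ with the tame vertices, peeled at threshold $\nu k$.

**Lemma 5.3.** *No vertex of $N_i$ survives in $\Gamma_i$.*

*Proof.* Suppose some vertex of $N_i$ survives. Apply Lemma 3.2. Call a vertex that carries the resulting legs a *hub*, and include $h$ among the hubs. Absorb the legs of hubs of very small mass into the remainder. Then the pruned remainder has at most $5\beta k$ vertices, and every hub carries linear mass.

Embed the pruned remainder in $\Gamma_i$, with $B$ in $Y_i$ and with $h$ on a vertex of $N_i$. Let the legs of hub $y$ have $\alpha_y$ vertices in $A$ and $\beta_y$ vertices in $B$. Take disjoint slices, one for each hub, with densities $p_y$ to be specified. Let $\gamma'\gg\kappa$ be tiny in terms of $\gamma$, these densities and the number of hubs. We shall apply Lemma 4.2 with $\gamma'$.

A hub in $B$ reserves a set of kind (i) in its slice, for its pruned legs. So it needs density $(1+\varepsilon_4)\alpha_y/x(u)$, where $u$ is its image.

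**Serving a hub in $A$.** Let its image be $w$. Choose a set $E\subseteq N(w)$ of at most $k$ *entries* and a set $X'\subseteq L$ of *partners*.

Call a vertex of $L$ *popular* if it is adjacent to $\kappa k$ entries $u$ with $x(u)<3k$. There are at most $3k/\kappa$ popular vertices. Call an entry *free* if it has $3k$ neighbours in $L$, or $\gamma'k$ unpopular neighbours in $L$. A set of at most $2k$ unpopular vertices sends at most $2\kappa k^2$ edges to entries with $x<3k$. So free entries satisfy the degree condition in Lemma 4.2(ii).

We can therefore deal with a pruned leg in either of two ways.

- We can reserve one free entry for it, to be used in Lemma 4.2.
- Suppose linearly many unused non-free entries each have linearly many unused popular partners. These edges span $O(k)$ vertices, so they contain a subgraph of linear minimum degree. We can embed the leg there, with $B$ on entries and $A$ on partners.

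Either way, the leg uses at most its mass in entries and at most its mass in partners.

Work in the slice of $y$, and let the normalised mass served be the time. Let the free entries form one class, with deadline $k$. Group the others by $d_{X'}$ in intervals of length $\gamma k$. If $E\cap X'=\emptyset$, then Lemma 4.3 serves normalised mass $\min(\mathrm{cap}_{X'}(E),k/2)-O(\gamma)k$. We call this number the *rate* of $w$.

With $E=N_S(w)$ and $X'=L$, tame vertices have rate $(1-O(\varepsilon_4))a$.

**The case $i=2$.** For $w\in N_2$ take $E=N_{S\cup I}(w)$ and $X'=X$. By Lemma 2.3, the rate is at least $(1+\varepsilon_2^3)a$. Give every hub the density needed to serve all its legs. The densities sum to at most $1+O(\varepsilon_3)-\varepsilon_2^3\sigma_1<1$. Lemma 4.2 completes the embedding.

**The case $i=3$.** Lemma 4.4 applies to the vertices of $N_3$. So all hubs are served at rate at least $(1-\sqrt{\varepsilon_1})a$.

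At $h$, we use only unmarked entries for this. We then serve additional lean legs at $h$, with $ck/4$ vertices in total after normalisation. To do so, apply Lemma 4.4(ii) to the used part of $L$. In its first alternative, we serve one more pruned leg through marked entries and repeat. In its second alternative, we reserve a set of kind (i) for all remaining additional legs, unpruned.

The rate of $h$ thus rises by at least $c\sigma_1k/10$. The densities again sum to less than $1$, and Lemma 4.2 applies.

**The case $i=1$.** Each hub $y$ with image $w\in N_1$ gets a *level* $\lambda_y<1$. It serves pruned legs of mass $\lambda_y\alpha_y+o(k)$ in its slice, taking the legs with the largest proportion of $B$-vertices first. The remaining legs contain at most $(1-\lambda_y)\beta_y+o(k)$ vertices of $B$. We choose the levels as follows.

- If $j(w)\ge\sigma^2k$, the rate is at least $j(w)/(\rho+2\varepsilon_4)$. We take $\lambda_y=j(w)/b+\varepsilon_4$ for $y\ne h$, and $\lambda_h=j(w)/b-\varepsilon_2$.
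- If $j(w)<\sigma^2k$, take as entries $k/2$ neighbours with $x\ge\sigma k$, and let $X'=L$. The two methods above serve normalised mass $\sigma k/5$, even though entries may lie in $L$. We take $\lambda_y=\sigma/8$.

All other hubs are served completely, as before. Every hub needs density at most $(1+O(\varepsilon_3))\alpha_y/a$, and $h$ needs at most $(1-\varepsilon_2/2)\alpha_h/a$. So the densities sum to less than $1$. So far, each hub has used or reserved at most $\alpha_y+O(\gamma')k$ vertices of $L$.

Now take the hubs in $N_1$ in order of decreasing level. For each, reserve a set of kind (i) anywhere in $G$ for its remaining legs, unpruned. When hub $y$ has been dealt with, the number of used or reserved vertices of $L$ is at most
$$a+(1-\lambda_y)b+O(\beta)k .$$
For $y\ne h$, and for $y=h$ when $j(w)<\sigma^2k$, this is less than $k-j(w)\le x(w)$.

In the remaining case, $h$ has used only $\lambda_h\alpha_h+O(\gamma')k$ vertices of $L$ in its slice. So we may subtract $(1-\lambda_h)\alpha_h$ from the bound. This is at least $\varepsilon\varepsilon_1\sigma_1k/2\gg\varepsilon_2k$, which is enough. So all the reservations are possible.

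All levels are at least $\sigma^2/2$. Hence at least $\sigma^2(b-a)/2-o(k)$ leaves are postponed, and Lemma 4.2 applies. ∎

**Lemma 5.4.** *$T$ is not of Type A.*

*Proof.* Let $N=N_1\cup N_2\cup N_3$. Suppose that $g_1\ge|N_i|$ vertices of $L$ and $g_2$ vertices of $Y_i$ were peeled in forming $\Gamma_i$. Then
$$\gamma kg_1\le\nu k(g_1+g_2),\qquad g_2a/2\le\nu k(g_1+g_2)+\Omega k(|Z|+|N|).$$
Hence $|N|=O(\nu)|Z|$.

Now $\mathrm{ch}-\mathrm{bon}$ is at least $\varepsilon_4/2$ on $Z$, and is nonnegative on the tame vertices. On $N$ it is bounded below in terms of $\varepsilon$. So its sum is nonnegative, contrary to Lemma 2.2. ∎

### 5.3 Trees of Type C

Suppose $T$ is of Type C, with $\alpha(T(y_{12}))\ge\sigma_1k$. Take slots by Lemma 3.4. Put $n=|V(G)|$, so that $n\le2|L|/\delta$. Fix
$$\sigma_1,\beta_0,\delta\gg\eta\gg\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3\gg\varepsilon_4\gg\omega\gg\gamma\gg\zeta\gg1/\Omega\gg\nu\gg\tau ,$$
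where $1/\omega$ and $\eta/\omega$ are integers. Put $a_1=(1+\varepsilon_4^2)a$ and $\bar x=\min(x,k)$.

#### 5.3.1 The four configurations

Let $L=X\cup I$ be a partition. Each configuration concerns a vertex $w\in X$ and a number $x^*$. It requires that $w$ has $\gamma k$ neighbours $u$ with $x(u)\ge x^*$, together with the conditions below. Except in (◇2), we take $I=\emptyset$.

**(◇1)** $j(w)<\sigma^2k$, the vertex $w$ is not starved, and $x^*=\bar x(w)$.

**(◇2)** $j(w)\ge\sigma^2k$ and $x^*=\max(x(w),a_1)$. The vertex $w$ has $z$ neighbours $v\in I$ with $d_X(v)\ge x^*-\omega k$, and at most $\omega k$ other neighbours in $I$. Moreover,
$$\mathrm{cap}_X(N_S(w))+z\ge\min\Big(a_1,\frac{j(w)\,a_1}{k-a_1}\Big).$$

**(◇3)** $j(w)\ge\sigma^2k$, $x^*=x(w)\ge(1+\varepsilon_1)a$ and $\theta(w)\le\rho+\sqrt{\varepsilon_2}$.

**(◇4)** $w$ is not closed, $|x(w)-a|\le\varepsilon_1a$, $\theta(w)\le\rho+\sqrt{\varepsilon_2}$ and $x^*=(1-\sqrt{\varepsilon_1})a$.

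In (◇4), the $\gamma k$ neighbours exist automatically, by Lemma 2.3(i).

**Lemma 5.5.** *For any partition, fewer than $\gamma|L|$ vertices are in each configuration.*

*Proof.* Suppose not. We embed $T$ in five steps.

**Step 1: cutting the tree.** Repeatedly cut off a lowest vertex whose remaining subtree has more than $\tau k$ vertices. This gives boundedly many cut vertices, whose removal leaves components with at most $\tau k$ vertices.

The cut vertices in $B$ are the *$B$-hubs*. The *$A$-hubs* are the root, the cut vertices in $A$, the parents of $B$-hubs, and the children $y$ of $B$-hubs with $|T(y)|>\sqrt k$. There are $O(\sqrt k)$ hubs.

The components of $T$ minus the hubs are legs at $B$-hubs, and *shrubs*. A shrub has its root in $B$, and all its outside neighbours are $A$-hubs. Let the legs have $s_B$ vertices and mass $\alpha_B$ in total. Then $\alpha_B\le a-\beta_0k$.

For $1\le i\le1/\omega$, put $q_i=i\omega$. A shrub $F$ has *type $i$* if $q_i-\omega\le\alpha(F)/|F|<q_i$. Let $s_i$ be the total number of vertices in shrubs of type $i$.

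**Step 2: classes and slices.** Call $u\in S$ *huge* if $x(u)>\Omega k$. There are at most $n/\Omega$ huge vertices. The four *parts* of $G$ are $X$, $I$, the huge vertices, and the rest of $S$.

Split each part into *classes* according to the numbers $\min(d_Z(u),k)$ for the four parts $Z$, rounded down to multiples of $\omega k$. Write $m_{K,Z}$ for the rounded value on class $K$. There are at most $\omega^{-5}$ classes.

By the pigeonhole principle, there are a vertex $w_0$ and a set $H$ of vertices in the configuration with the following properties. Each $w\in H$ has at least $n_K-\zeta k$ neighbours in each class $K$, where $n_K=\min(d_K(w_0),k)$. The ratio $|H|/n$ is bounded below in terms of $\zeta$. From now on $j$, $z$ and $x^*$ refer to $w_0$.

Split $V(G)$ into slices $V_0,V_B,V_1,\dots,V_{1/\omega}$. Their densities $p_0,p_B,p_i\ge\omega^2$ are fixed in Step 5. Split each slice at random into $1/\omega$ *cells* of equal density. An $\eta$-fraction of the cells is marked. A *region* is a union of cells.

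Call a vertex $u$ *typical* if its degree into each class within each region is within $\nu\max(\deg u,k)$ of its expectation. We may fix an outcome in which at most $\nu kn$ edges meet atypical vertices. We may also assume that at least $p_0|H|/2$ vertices of $H\cap V_0$ are typical and, in (◇4), satisfy Lemma 4.4 in every slice $V_i$. Let $H'$ be the set of these vertices.

**Step 3: extending by one shrub.** For each class $K$ and region $R$, let $E_{K,R}$ be the set of typical vertices of $K\cap R$. For each non-huge $K$, each part $Z$ with $m_{K,Z}>0$, and regions $R,R'$, let $P=P_{K,R,Z,R'}$ be the set of typical vertices of $Z\cap R'$. Apply the following deletions for as long as possible.

1. Delete a vertex from $P$ if it has fewer than $\nu k$ neighbours in $E_{K,R}$. For huge vertices the threshold is $2k$.
2. Delete a vertex from $E_{K,R}$ if $\zeta k/2$ of its neighbours in some $Z\cap R'$ lie outside the corresponding set $P$.
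3. Delete a vertex from $E_{K,R}$ if it has fewer than $\nu k$ neighbours in $H'$. For huge vertices the threshold is $10k$.
4. Delete a vertex from $H'$ if $\zeta k/2$ of its neighbours in some $K\cap R$ lie outside $E_{K,R}$.

In the following estimates the implied constants depend on $\zeta$ but not on $\Omega$. Rule 2 deletes $O(\nu)n$ vertices because of non-huge parts $Z$, and these vertices have degree at most $\Omega k$. It deletes $O(1/\Omega)n$ vertices because of the huge part, and these have degree at most $k$. So rules 2 and 3 and the atypical vertices together remove $O(1/\Omega)kn$ edges between $H'$ and the sets $E_{K,R}$. Hence rule 4 deletes $O(1/\Omega)n$ vertices, and $H'$ stays nonempty.

Split $H'=H_1\cup H_2$ so that each vertex of each $E_{K,R}$ has $\nu k/3$ neighbours in $H_1$, and each huge one has $2k$ neighbours in $H_2$. A random split does this, by the Lovász Local Lemma [EL75]. Each requirement concerns at most $10k$ chosen neighbours and fails with exponentially small probability. It depends on only $O(k^2)$ other requirements, because vertices of $H'$ have degree at most $\Omega k$.

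> **Claim.** Let at most $k+1$ vertices be used. Let $w\in H'$ and $m_{K,Z}>0$. Suppose $w$ has $\zeta k$ unused neighbours in $K\cap R$, each with $\zeta k$ unused neighbours in $Z\cap R'$. Then any shrub, pruned or not, can be attached to $w$ on unused vertices. Its $B$-vertices go to $E_{K,R}$. Its $A$-vertices go to $Z\cap R'$, or to $H_2$ if $K$ is huge.

To prove the claim, let $E=E_{K,R}$. Every vertex of $H'$ has all but $\zeta k/2$ of its neighbours in $K\cap R$ inside $E$.

If $K$ is huge, then, since $K$ is a class of huge vertices of $S$, we take $Z=X$ in all applications, and we embed greedily between $E$ and $H_2$. For this we need every vertex of $H'$ to have $\zeta k/2$ unused neighbours in $E$. If $Z$ is huge, we embed greedily between $E$ and $P$. For this we need every vertex of $E$ to have $\zeta k/2$ unused neighbours in $P$. So in these two cases we add the following hypothesis to the claim: *fewer than $p(R)n_K-2\zeta k$ vertices of $K\cap R$ are used, or fewer than $p(R')m_{K,Z}-2\zeta k$ vertices of $Z\cap R'$ are used, respectively.* Here $p(R)$ is the density of $R$. Under this hypothesis both greedy embeddings work, by typicality.

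Otherwise, the double graph on $(E,P)$ has degrees between $\nu k$ and $\Omega k$. Delete the used vertices and peel at threshold $\tau k$. If $g$ vertices are peeled, then $\nu kg\le3\Omega k^2+\tau kg$. So peeling removes only $O(\tau)k^2$ edges. But at least $\zeta^2k^2/4$ edges meet the unused neighbours of $w$ in $E$. So one of these neighbours survives, and we embed the shrub greedily from it. This proves the claim.

We now embed the hubs and shrubs from the root downwards. Each $A$-hub goes to an unused vertex of $H_1$. Each $B$-hub goes to $E_{K,V_B}$, for a class $K$ with $n_K\ge\gamma\omega^5k$ whose vertices have $x\ge x^*-2\omega k$. Each shrub of type $i$ goes to $V_i$, apart from vertices placed in $H_2$. Step 4 describes how.

**Step 4: the schedule in one slice.** Fix $i$ and put $q=q_i$. Counts refer to $V_i$ and are normalised.

Call $(K,Z)$ *open* if at most $n_K-\omega^{10}k$ vertices of $K$ are used and at most $m_{K,Z}-\omega^{10}k$ vertices of $Z$ are used. We use the same word for a single cell in place of $V_i$, with the corresponding degree multiplied by $\omega$. For an open pair, the claim applies at every vertex of $H'$.

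We prune a shrub whenever $Z\subseteq L$. The *duration* of a shrub $F$ is $q|F|$. It bounds the number of $A$-vertices. Up to a total error $O(\sqrt k)$, it also bounds the number of $B$-vertices after pruning.

For the first three configurations we define numbers $\mu,m_1,m_2$:

| | $\mu$ | $m_1$ | $m_2$ |
|---|---|---|---|
| (◇1) | $\sigma k/5$ | $\mu$ | $(1-\sigma^2)k-2\mu$ |
| (◇2) | $\min(\mathrm{cap}_X(N_S(w_0)),a_1)$ | $\min(\mu+z,a_1)$ | $k(1-m_1/a_1)$ |
| (◇3) | $j/(\rho+\sqrt{\varepsilon_2})$ | $\mu$ | $x^*-\mu$ |

Put $z_1=m_1-\mu$. Let $\mu'=2\mu$ in (◇1), and $\mu'=\mu$ otherwise. In all three cases,
$$m_1\ge\sigma^3k,\qquad 2m_1+m_2\le k-\sigma^3k,\qquad m_1+m_2\le x^*.\tag{5.2}$$
If $m_2>0$, then $z_1=z$ in (◇2), and in all cases $d_X(w_0)\ge\mu'+m_2-\omega k$. Let $c_q=\sigma^4\min(q,1-2q)^+$ in (◇3), and $c_q=0$ otherwise. Let $\Delta=50\omega k$.

The shrubs of type $i$ are handled in three phases, in the order in which they arrive. A phase with a nonpositive budget is skipped.

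*Phase 1* uses pairs $(K,X)$ for total duration $\mu-\Delta$. In (◇2) and (◇3) we take classes $K\subseteq S$ and apply Lemma 4.3. In (◇1) we take any classes with $m_{K,X}\ge\sigma k-\omega k$; these contain $k/2$ neighbours of $w_0$. This phase uses at most $\mu'$ vertices of $X$, and at most $2\mu$ vertices in all.

*Phase 2* uses classes $K\subseteq X$, and runs until a counter reaches $m_2(1+c_q)-\Delta$. A *normal* step increases the counter by $|F|$.

Such a step uses at most $(1-\min(q,1-2q)^++\omega)|F|$ vertices of $X$, up to the error $O(\sqrt k)$. This is because the shrub is pruned if $Z\subseteq L$, and its $A$-vertices avoid $X$ otherwise. So at most $\mu'+m_2-\Delta/2$ vertices of $X$ are ever used, and some class $K\subseteq X$ has room.

If $(K,Z)$ is open for some $Z\ne I$, we make a normal step. Suppose it is not. By (5.2), at most $k-2z_1-\sigma^3k/2$ vertices outside $I$ are used. The vertices of $K$ have degree at least $k-2k/C$. So $m_{K,I}\ge2z_1+\sigma^3k/4$.

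We then make a *special* step. It puts the $A$-vertices in $I$, in the first cell whose special steps have total duration below $2z_1\omega$. It increases the counter only by the number of $B$-vertices embedded.

If there is no such cell, we make a normal step with $(K,I)$. This pair is open, since at most $2m_1+m_2$ vertices are used in all.

*Phase 3* concerns (◇2) only. Suppose special steps have entered $\ell$ cells. In the other cells, $I$ is unused. There we use pairs $(K,X)$ with $K\subseteq I$ and $m_{K,X}\ge x^*-2\omega k$, for total duration $z_1(1-\ell\omega)-\Delta$. Such a pair is always open, because at most $m_1+m_2-\Delta\le x^*-\Delta$ vertices of $X$ are used.

Let the shrubs of the special steps have $s$ vertices in total. Then $qs\ge2(\ell-1)z_1\omega$. After pruning, they contain at most $(1+\omega)s/2+o(k)$ vertices of $B$. So Phase 2 serves at least $(1-\omega)(\ell-1)z_1\omega/q-o(k)$ vertices more than its counter shows. This makes up for the cells lost in Phase 3. Altogether the slice accommodates shrubs with
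$$(1-\sqrt\omega)\big(m_1/q+m_2(1+c_q)\big)\tag{5.3}$$
vertices, normalised.

In (◇4), Phase 1 uses unmarked cells of $S$ for duration $(1-5\varepsilon_1)a$. This is possible by the calculation in Lemma 4.4(i). We then serve shrubs with $ck/4$ further vertices, where $c=\eta^{20}$, as follows.

If the huge vertices include $ck/3$ marked neighbours of $w_0$, they give open pairs for a further $ck/4$ vertices, by the counts alone. Otherwise, apply Lemma 4.4(ii) at the current hub to the used part of $L$.

- In its first alternative, many unused, marked, non-huge neighbours have many unused neighbours in $L$.
- In its second alternative, the hub has many unused neighbours in $L$. Each typical one has many unused neighbours, since at most $2a+ck$ vertices are used. If these lie in the huge part, we need the additional hypothesis of the claim. It holds because the vertex has degree at least $k-2k/C$ while at most $2a+ck$ vertices are used: some part $Z$ has $m_{K,Z}$ exceeding its used portion by $\varepsilon k/8$.

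Either way, the claim applies to some class $K$ and part $Z$. So in (◇4) we replace (5.3) by $(1-5\varepsilon_1)a/q+ck/4$.

**Step 5: the densities.** Let $p_i$ be $\omega^2$ plus $s_i$ divided by the quantity (5.3). Let $p_B=(1+\sqrt\omega)\alpha_B/x^*+\omega^2$. We must show that these densities sum to at most $1-\omega$. The rest is $p_0$.

In (◇4), the sum is at most
$$\big(1+O(\sqrt{\varepsilon_1})\big)\Big(\frac{\alpha_B}a+\sum_i\frac{q_is_i/a}{1+cq_i/4}\Big)+O(\omega).$$
The shrubs with $q_i\ge\beta_0/2$ have mass at least $\beta_0k/3$. So the sum is less than $1-\omega$.

In the other configurations, put
$$M=\frac{m_1}a+\frac{m_2}k,\qquad \Lambda(q)=\frac{m_1q/a^2+m_2/k^2}{M^2},\qquad q_B=\frac{\alpha_B}{s_B}.$$
By the Cauchy–Schwarz inequality,
$$\frac q{m_1+m_2}\le\frac1{m_1/q+m_2}\le\Lambda(q)\qquad(0<q\le1).\tag{5.4}$$
Moreover, $\Lambda(q_B)s_B+\sum_i\Lambda(q_i)s_i\le(1+O(\omega))/M$.

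In (◇1) and (◇2) we have $M\ge1+\sigma^3\varepsilon_4^2/2$, which suffices.

In (◇3) we have $M\ge1-O(\sqrt{\varepsilon_2})$, and $m_1/k$ and $m_2/k$ are bounded below in terms of $\varepsilon_1$. The second inequality of (5.4) is an equality only for $q=a/k$. There $c_q>0$, and the first inequality is strict. By compactness, there is $c'>0$, independent of $\varepsilon_2$, such that both $q/(m_1+m_2)$ and $1/(m_1/q+m_2(1+c_q))$ are at most $(1-c')\Lambda(q)$ for all $q$. This again suffices.

It remains to embed the pruned legs at the $B$-hubs. Each $B$-hub has more than $\alpha_B+\omega^3k$ unused neighbours in $L\cap V_B$. So we can reserve sets of kind (i).

We check the total number of vertices required by Lemma 4.2. In (◇4) it is at most $2a+ck$. Otherwise, the shrubs of type $i$ take at most $p_i(k-\sigma^3k/2)$ vertices. The legs take at most $\min(2\alpha_B,s_B)\le(2m_1+m_2)\Lambda(q_B)s_B$ vertices. So the total is at most $k-\sigma^3k/4$. Lemma 4.2 embeds $T$, a contradiction. ∎

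#### 5.3.2 Almost all vertices are closed

**Lemma 5.6.** *At most $\eta|L|$ vertices of $L$ are not closed.*

*Proof.* Let $I$ be the set of non-starved $v\in L$ such that $x(v)\ge a_1$, $\theta(v)\le\rho+2\varepsilon_3$, and fewer than $\gamma k$ neighbours $u$ have $x(u)\ge\bar x(v)$. Then $I$ spans at most $\gamma k|L|$ edges.

An edge $vw$ with $v\in I$ and $w\in X$ is paying if $x(w)<\bar x(v)$ and $d_X(v)\ge\bar x(v)-\omega k$. At most $3\gamma k|L|/\omega$ edges between $I$ and $X$ are not paying. Hence
$$\sum_{v\in I}\mathrm{ch}(v)\ge\sum_{v\in I}\rho\Big(\frac{\bar x(v)}a-1\Big)-O(\gamma)|L|.$$
Every term on the right is nonnegative. A non-closed $v\in I$ either contributes at least $\varepsilon_1$, or is in (◇4).

Call a non-starved $w\in X$ *promising* if it meets at most $\omega k$ non-paying edges to $I$, and has
$$\mathrm{ch}(w)\le\begin{cases}\varepsilon_3&\text{if $w$ is not closed},\\-\varepsilon_4&\text{if $w$ is closed.}\end{cases}$$
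We show that every promising vertex is in some configuration.

First suppose $x(w)\ge a_1$. Then $w$ has $\gamma k$ neighbours with $x\ge\bar x(w)$. Indeed, either $z(w)\ge\gamma k$, or $\theta(w)\le\rho+2\varepsilon_3$ and we use $w\notin I$. In particular, if $j(w)<\sigma^2k$, then $w$ is in (◇1). So assume $j(w)\ge\sigma^2k$.

Suppose that $w$ is closed, or that $z(w)\ge\varepsilon_2k$. Lemma 2.3 gives the capacity inequality of (◇2). In the closed case, the same computation gains a factor $1+\varepsilon_4/O(1)$ from the negative charge. If $x(w)<a_1$, the required neighbours come from $I$ when $z(w)\ge\gamma k$. Otherwise $\theta(w)\le\rho-\varepsilon_4/2$, and they come from Lemma 2.3(i).

In the remaining case, $w$ is not closed and $\theta(w)\le\rho_w+O(\varepsilon_2)$. There are three possibilities:

- if $x(w)\le(1-\varepsilon_1)a$, then $w$ is in (◇2) with $I=\emptyset$, by Lemma 2.3;
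- if $x(w)\ge(1+\varepsilon_1)a$, then $w$ is in (◇3);
- otherwise $w$ is in (◇4).

By Lemma 5.5, only $O(\gamma)|L|$ vertices are promising. Only $O(\gamma)|L|$ vertices meet more than $\omega k$ non-paying edges to $I$. All charges are bounded below in terms of $\varepsilon$. So if $N$ is the set of non-closed vertices, Lemma 2.2 gives
$$\varepsilon_3|N|-\varepsilon_4|L|-O(\gamma)|L|\le O(1/\Omega)|L|.$$
The lemma follows. ∎

#### 5.3.3 Linking two blocks

**Lemma 5.7.** *$T$ is not of Type C.*

*Proof.* Let $\eta'=10\sqrt\eta$. A *block* is a set $R=P\cup Q$ with $P\subseteq L$ and $Q\subseteq S$ such that:

- $|P|=a\pm\eta'k$ and $|Q|=b\pm\eta'k$;
- $|N(w)\triangle R|\le\eta'k$ for all $w\in P$;
- $|N(u)\triangle P|\le\eta'k$ for all $u\in Q$.

Let $v$ be closed, with fewer than $\sqrt\eta k$ non-closed co-centres. For a closed co-centre $w$, the sets $Q_w$ and $Q_v$ intersect, so $|P_w\triangle P_v|\le2\eta k$. Hence the closed co-centres of $v$ and the set $Q_v$ form a block containing $v$. By Lemma 5.6, this applies to all but $5\sqrt\eta|L|$ vertices of $L$.

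Two intersecting blocks agree up to $O(\eta')k$ vertices, and at most $2\eta'k^2$ edges leave a block. Take a maximal family of disjoint blocks, and let $N$ be its size. It misses only $O(\eta')kN$ vertices of $L$. By Lemma 2.1(a) and (b), it misses only $O(\eta')kN$ vertices of $S$ as well.

For a block $R$ in the family, let $Z_R$ consist of $R$ and the vertices with $\delta k/2$ neighbours in $R$. Then $|Z_R\setminus R|=O(\eta')k$. The set $Z_R$ avoids the other blocks of the family, and $G-Z_R$ has minimum degree at least $\delta k/3$ if it is nonempty.

**Suppose $Z_R=V(G)$.** Then $n=k\pm O(\eta')k$ and $L_0=\emptyset$. Every vertex of $L$ has $\varepsilon k$ neighbours in $Q$. By Lemma 2.1(c), the average of $x(u)$ exceeds $a-1$. So fewer than $(|L|-a+1)n$ pairs in $L\times V(G)$ are non-adjacent.

Apply Lemma 4.5 to $(L,Q)$. We have $m<3(|L|-a+1)$ and $e=o(m)$, so $e\le|L|-a$. Hence $T$ embeds.

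**So $Z_R\ne V(G)$ for every $R$.** Since $G$ is connected, at least $\delta k/3$ vertices outside $Z_R$ lie within distance $2$ of $Z_R$. Fewer than $\delta kN/3$ vertices are uncovered. So one of these vertices lies in another block, or two blocks share such a vertex.

Either way, there are distinct blocks $R_1=P_1\cup Q_1$ and $R_2=P_2\cup Q_2$ and a path $w_0\dots w_\ell$ with $\ell\le5$. Here $w_0\in Z_{R_1}$, $w_\ell\in R_2$, and $w_1,\dots,w_\ell\notin Z_{R_1}$.

The vertex $w_0$ has $\delta k/4$ neighbours in $Q_1$ or in $P_1$. In the first case $w_0\in L$, and we embed on it whichever of $y_1,y_2$ lies in $A$. In the second case we embed on it whichever of them lies in $B$.

Continue the path $y_0\dots y_{12}$ along $w_1,\dots,w_\ell$ and then inside $R_2$. Use an edge inside $P_2$ if necessary, so that $y_{12}$ lands in $P_2$ if $y_{12}\in A$, and in $Q_2$ otherwise. Then complete the embedding in three steps.

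1. Embed greedily in $G-Z_{R_1}$ the unpruned side branches of the path vertices strictly between $w_0$ and $y_{12}$. They have at most $\delta k/10$ vertices.
2. Embed the pruned tree $T(y_{12})$ greedily in $R_2$, with $A$ in $P_2$. Its mass is at most $a/2$.
3. Embed the rest of $T'$ greedily in $R_1$, with $A$ in $P_1$, starting with the remaining neighbours of the vertex on $w_0$. There are at most $\delta k/10+1$ such neighbours, and the mass of this part is at most $a-\sigma_1k$.

Adding the postponed leaves, we obtain a copy of $T$. ∎

## 6 Proof of Theorem 1.3 and its corollaries

*Proof of Theorem 1.3.* If the theorem fails, we obtain a sequence of counterexamples as in Section 2.2. After passing to a subsequence, its trees are of Type B, Type A or Type C. These possibilities are excluded by Lemmas 5.1, 5.4 and 5.7. ∎

*Proof of Corollary 1.4.* Add leaves to the other colour class, so that the tree has $k$ edges and a class $A$ of size $a\le r(k+1)$. We have $rn\ge an/(k+1)>(a-1)n/k$. So if $a\ge rk/4$, then Theorem 1.3 applies.

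Suppose $a<rk/4$. Consider the double graph between the vertices of degree at least $k$ and all vertices. It has at least $rkn$ edges and at most $2n$ vertices. So it has a subgraph of minimum degree at least $rk/2>2a$. Embed the pruned tree there, with $A$ on vertices of degree at least $k$, and add the postponed leaves. ∎

*Proof of Corollary 1.5.* Apply Corollary 1.4 with $r=1/(2+2\alpha)$ and with $\lceil(1+\alpha)k\rceil$ in place of $k$. ∎

## 7 Concluding remarks

We used $r<\frac12$ to postpone linearly many leaves. This gives the spare degree in Lemma 4.1, and the spare room in Configurations (◇1) and (◇3). For balanced trees with few leaves there is no such room, and the argument does not apply. Since we argued with sequences of counterexamples, we also obtain no explicit value of $k_0$.

## References

[AKS95] M. Ajtai, J. Komlós, E. Szemerédi. On a conjecture of Loebl. In *Graph Theory, Combinatorics, and Algorithms*, Wiley, 1995.

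[Coo09] O. Cooley. Proof of the Loebl–Komlós–Sós conjecture for large, dense graphs. *Discrete Math.* 309 (2009).

[EFLS95] P. Erdős, Z. Füredi, M. Loebl, V. T. Sós. Discrepancy of trees. *Studia Sci. Math. Hungar.* 30 (1995).

[EL75] P. Erdős, L. Lovász. Problems and results on 3-chromatic hypergraphs and some related questions. In *Infinite and Finite Sets*, North-Holland, 1975.

[HKPSSS17] J. Hladký, J. Komlós, D. Piguet, M. Simonovits, M. Stein, E. Szemerédi. The approximate Loebl–Komlós–Sós Conjecture I–IV. *SIAM J. Discrete Math.* 31 (2017).

[HP16] J. Hladký, D. Piguet. Loebl–Komlós–Sós Conjecture: dense case. *J. Combin. Theory Ser. B* 116 (2016).

[KPR20] T. Klimošová, D. Piguet, V. Rozhoň. A version of the Loebl–Komlós–Sós conjecture for skew trees. *European J. Combin.* 88 (2020); arXiv:1802.00679.

[Pok24] A. Pokrovskiy. Hyperstability in the Erdős–Sós Conjecture. arXiv:2409.15191.

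[PS12] D. Piguet, M. Stein. An approximate version of the Loebl–Komlós–Sós conjecture. *J. Combin. Theory Ser. B* 102 (2012).

[Roz18] V. Rozhoň. Bachelor's thesis, Charles University, 2018.

[RS26] O. Riordan, A. Scott. A short proof of the Erdős–Sós Conjecture. arXiv:2609.15893.

[Woo26] D. R. Wood. The Erdős–Sós Theorem. arXiv:2609.17877.

[Zha11] Y. Zhao. Proof of the $(n/2-n/2-n/2)$ conjecture for large $n$. *Electron. J. Combin.* 18 (2011).
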